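\documentclass[leqno,11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newenvironment{pf}[1][Proof]{\par\noindent{\bf #1} ---\ }{\ $\Box$\par\bigskip}
\title{Autonomous Double Integrals with Borel Integrands:\\
Lipschitz Regularity of Minimizers\\
and DuBois-Reymond Necessary Conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider scalar autonomous functionals $\int L(u,Du)\,dx$ in two independent variables. We prove that every local minimizer is locally Lipschitz as soon as $L$ is a Borel function which is locally bounded and superlinear in the gradient. The Lagrangian need not be convex, continuous, or elliptic, and its growth from above is not tied to its growth from below. Under the same hypotheses we obtain the DuBois-Reymond necessary condition. The regularity theorem was known in this generality for one independent variable. It is false for three or more, and for vector-valued maps of the plane, so the case treated here was the only one left.
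\end{abstract}

\section{Introduction}

Let $\Omega$ be an open subset of $\R^2$. We are interested in the regularity of the real-valued functions $u$ which minimize the autonomous double integral
\begin{equation}\label{F}
\int_\Omega L(u(x),Du(x))\,dx .
\end{equation}
All we require of the Borel function $L\colon\R\times\R^2\to\R_+$ is that it be superlinear in its second argument and locally bounded. More precisely, there are $\Theta,\Psi\colon\R_+\to\R_+$, with $\Psi$ nondecreasing, such that
\begin{gather}
\lim_{r\to\infty}\frac{\Theta(r)}{r}=+\infty,\qquad L(s,p)\ge\Theta(|p|)\quad\text{for all }(s,p),\label{H1}\\
L(s,p)\le\Psi(R)\quad\text{whenever }|s|\le R,\ |p|\le R.\label{H2}
\end{gather}
We say that $u\in W^{1,1}(A)$ \emph{minimizes in} a bounded open set $A$ if $\int_AL(u,Du)\,dx$ is finite and does not exceed $\int_AL(v,Dv)\,dx$ for any $v\in u+W^{1,1}_0(A)$. A \emph{local minimizer} in $\Omega$ is a function which minimizes in every open set $A\Subset\Omega$.

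For simple integrals these hypotheses are enough. Following the work of Tonelli, of Clarke and Vinter \cite{CV}, and of Ambrosio, Ascenzi, and Buttazzo \cite{AAB}, Dal Maso and Frankowska \cite{DF} showed that every minimizing curve of a Borel, superlinear, locally bounded autonomous Lagrangian is Lipschitz. (They need the upper bound only for small velocities.) The underlying reason is that the energy $p\cdot L_p-L$ is constant along minimizers, and is large when the velocity is large.

For multiple integrals the conservation of energy becomes a divergence condition, which gives no pointwise bound, and the known Lipschitz estimates require much more structure. They follow two main lines.

The first concerns convex integrands $F(Du)$ whose Hessian lies between $|Du|^{p-2}$ and $|Du|^{q-2}$, and starts with Marcellini \cite{Mar}. In the plane Sch\"affner \cite{Sch} proved Lipschitz regularity for $q<3p$ and left open whether this restriction is optimal. Arbitrary exponents $2\le p<q$ are allowed in \cite{DKK}, under an additional relation between the first and second derivatives of $F$.

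The second concerns a discontinuous dependence on $u$. If $L$ is comparable to a power $|Du|^p$, $p>1$, minimizers are H\"older continuous \cite{GG}. Lipschitz continuity is already delicate for a single jump, that is, for two-phase free boundary problems. It was proved by Alt, Caffarelli, and Friedman \cite{ACF} for the Laplacian and by Dipierro and Karakhanyan \cite{DK} for the $p$-Laplacian. Caffarelli, De Silva, and Savin \cite{CDS} proved it in the plane for viscosity solutions of problems governed by two different uniformly elliptic linear operators.

In Section~\ref{main} we show that for (\ref{F}) none of this structure is needed. Under (\ref{H1}) and (\ref{H2}) alone, every local minimizer is locally Lipschitz (Theorem~\ref{T1}). The Lipschitz constant is controlled by $\Theta$, $\Psi$, and the size of $u$, and does not involve the value of the functional (Theorem~\ref{T2}). With zero boundary values on a convex domain, regularity holds up to the boundary (Corollary~\ref{C}). These results apply, for instance, to free boundary problems with infinitely many phases, each with its own anisotropic, degenerate, or nonconvex energy and its own rate of growth, provided (\ref{H1}) and (\ref{H2}) hold.

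The outline of the proof comes from \cite{CDS}, where it is traced back to Bernstein and Hopf. If $u$ is very steep somewhere, one compares it with a steep one-dimensional solution $U$, finds a long and thin component of $\{u>U\}$ or of $\{u<U\}$, and excludes it by a barrier with curved level lines. In \cite{CDS} the thin component comes from the Hessian of $u$, and the barrier is given by a formula, thanks to uniform ellipticity. Here there is no equation, $u$ is not known to be continuous, and no formula for a barrier is available.

Our main step (Lemma~\ref{barrier}) is that a Lipschitz barrier exists for every $L$. We describe its level lines as graphs, which leads to a convex problem. We prescribe a bounded flux on two level lines, and we propagate this bound by a maximum principle for the conjugate function. The Hessian is replaced by a winding number attached to a loop of one-dimensional solutions. This is related to the use of the degree by Iwaniec, Kovalev, and Onninen \cite{IKO} for inner-variational equations. Continuity of $u$ is replaced by absolute continuity on lines.

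To compare $u$ with these functions we use calibrations (see, e.g., \cite{ABD}) and a relaxation result for Borel integrands (Lemma~\ref{relax}). Its proof combines the usual laminates with the iteration in Alberti's Lusin type theorem \cite{Alb}. For relaxation under some continuity in $u$ see \cite{BH} and the references there. The use of the convexified cost of a constant in truncation arguments, as in Lemma~\ref{bounded}, appears for continuous Lagrangians in \cite{BMT}.

In Section~\ref{DuB} we deduce the Weierstrass and DuBois-Reymond necessary conditions, with no further assumption on $L$ (Theorem~\ref{T3}). In Section~\ref{dim} we combine Theorem~\ref{T1} with \cite{DF} and with two classical examples. For maps from $\R^n$ to $\R^m$, autonomy, superlinearity, and local boundedness imply Lipschitz regularity exactly when $n=1$ or $(n,m)=(2,1)$ (Theorem~\ref{T4}).

\section{Lipschitz Regularity of Minimizers}\label{main}

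In this section and in the next one, $L\colon\R\times\R^2\to\R_+$ is a Borel function satisfying (\ref{H1}) and (\ref{H2}). We write $B(x,r)$ for the open disc, $|E|$ for Lebesgue measure, and $1_E$ for the characteristic function of $E$. By $W^{1,\infty}_0(A)$ we mean the Lipschitz functions on $\R^2$ which vanish outside $A$. Our main results read as follows.

\begin{Theorem}\label{T1}
Every local minimizer of (\ref{F}) in an open set $\Omega\subset\R^2$ is locally Lipschitz in $\Omega$.
\end{Theorem}

\begin{Theorem}\label{T2}
For every $\Lambda>0$ there is a constant $K=K(\Theta,\Psi,\Lambda)$ with the following property. If $0<r\le1$, if $u$ minimizes in $B(x_0,r)$, and if $|u|\le\Lambda$ and $\operatorname{osc}u\le\Lambda r$ in this disc, then $|Du|\le K$ a.e.\ in $B(x_0,r/2)$.
\end{Theorem}

\begin{Corollary}\label{C}
If $\Omega$ is bounded and convex and $u\in W^{1,1}_0(\Omega)$ minimizes in $\Omega$, then $u$ is Lipschitz in $\Omega$.
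\end{Corollary}

The proofs rest on several lemmas. Replacing $\Theta$ by a smaller function, we may assume that it is convex and nondecreasing. Let $L_0(s,\cdot)$ be the convex envelope of $L(s,\cdot)$ and $\partial L_0(s,p)$ its subdifferential at $p$. Then $L_0$ also satisfies (\ref{H1}) and (\ref{H2}).

For every ball $B\subset\R^3$ with rational center and radius, the set $\{(s,p)\mid(p,L(s,p))\in B\}$ is Borel. The projection theorem and the Aumann--von Neumann selection theorem \cite[Theorems III.22, III.23]{CaVa} therefore give Lebesgue measurable functions $P_j\colon\R\to\R^2$ such that, for every $s$, the points $(P_j(s),L(s,P_j(s)))$ are dense in the graph of $L(s,\cdot)$. By Lusin's theorem there are compact sets $S_1\subset S_2\subset\cdots$, covering almost all of $\R$, on each of which all the functions $P_j$ and $L(\cdot,P_j(\cdot))$ are continuous. We put
\[
N:=\{s\in\R\mid s\text{ is not a density point of any }S_n\}.
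\]
This is a Borel null set. The conjugate of $L(s,\cdot)$ is $\sigma\mapsto\sup_j(\sigma\cdot P_j(s)-L(s,P_j(s)))$, so $L_0$ is Borel on $(\R\setminus N)\times\R^2$. We shall often use that $Dv=0$ a.e.\ on $v^{-1}(Z)$ when $v$ is a Sobolev function and $|Z|=0$.

The first lemma turns an approximate solution of $Dv=P(v)$ into an exact solution on a large set.

\begin{Lemma}\label{lusin}
Let $A\subset\R^2$ be bounded and open, let $v$ be Lipschitz on $A$, and let $\eps,\delta\in(0,1)$. Let $S\subset\R$ be compact, let $S'$ be its set of density points, and let $P\colon S\to\R^2$ be continuous. Suppose that $v\in S'$ and $|Dv-P(v)|\le\delta$ outside a set of measure $\eps|A|$. Then there is $\tilde v\in v+W^{1,\infty}_0(A)$, with $|D\tilde v-Dv|\le C\delta/\eps$, such that $\tilde v\in S$ and $D\tilde v=P(\tilde v)$ outside a set of measure $C\eps|A|$. Here $C$ is an absolute constant.
\end{Lemma}

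\begin{pf}
Extend $P$ to a uniformly continuous function on $\R$, and put $\delta_n=4^{-n}\delta$, $\eps_n=2^{-n}\eps$, $v_0=v$. Suppose that
\begin{equation}\label{ind}
v_n\in S'\quad\text{and}\quad|Dv_n-P(v_n)|\le\delta_n\quad\text{on a measurable set }E_n .
\end{equation}
Let $F=(P(v_n)-Dv_n)1_{E_n}$. Consider the squares $Q\subset A$ of a grid of mesh $\rho$. Let $x_Q$ be the center of $Q$ and $F_Q$ the mean of $F$ on $Q$. Let $\zeta_Q$ be a cut-off function supported in $Q$, equal to $1$ on the concentric square of side $(1-\eps_n/2)\rho$, with $|D\zeta_Q|\le C/(\eps_n\rho)$. For $0<\tau<\delta_n\rho$ define
\[
v_{n+1}(x):=v_n(x)+\sum_Q\zeta_Q(x)\big(F_Q\cdot(x-x_Q)+\tau\big).
\]
Then $|v_{n+1}-v_n|\le2\delta_n\rho$ and $|Dv_{n+1}-Dv_n|\le C\delta_n/\eps_n$.

If $\rho$ is small, then $|P(v_{n+1})-P(v_n)|\le\delta_{n+1}/2$ everywhere. Moreover, outside a set of measure $2\eps_n|A|$, every $x\in E_n$ lies in a square $Q$ with $\zeta_Q=1$ near $x$ and $|F(x)-F_Q|\le\delta_{n+1}/2$. At these points $|Dv_{n+1}-P(v_{n+1})|\le\delta_{n+1}$. As $\tau$ varies, $v_{n+1}(x)$ sweeps an interval of length $\delta_n\rho$ lying within $2\delta_n\rho$ of the density point $v_n(x)$. By dominated convergence and Fubini's theorem, for small $\rho$ and a suitable $\tau$ we also have $v_{n+1}(x)\in S'$, after discarding a further set of measure $\eps_n|A|$.

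Thus (\ref{ind}) holds for $n+1$ on a set $E_{n+1}\subset E_n$ with $|E_n\setminus E_{n+1}|\le3\eps_n|A|$. The functions $v_n-v$ converge in $W^{1,\infty}_0(A)$. Since $S$ is closed, the limit $\tilde v$ of $v_n$ has the required properties a.e.\ on $\bigcap_nE_n$.
\end{pf}

\begin{Lemma}\label{relax}
Let $A$ be bounded and open, and let $w$ be Lipschitz on $A$ with $|w|\le R$ and $|Dw|\le R$. Let $E\subset A$ be a measurable set on which $w\notin N$ a.e. Then there are $w_j\in w+W^{1,\infty}_0(A)$, converging uniformly to $w$, with $|Dw_j|\le C(\Theta,\Psi,R)$ and
\[
\limsup_{j\to\infty}\int_EL(w_j,Dw_j)\,dx\le\int_EL_0(w,Dw)\,dx .
\]
\end{Lemma}

\begin{pf}
Here $C$ denotes constants depending only on $\Theta,\Psi,R$. Fix $\eps\in(0,1)$. We first consider an affine function $\ell(x)=s_0+p\cdot(x-x_0)$ with $s_0\notin N$, $|s_0|\le R$, $|p|\le R$. We claim that for every sufficiently small square $Q$ centered at $x_0$ there is $v\in\ell+W^{1,\infty}_0(Q)$ with
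\begin{equation}\label{cell}
|Dv|\le C,\qquad\int_QL(v,Dv)\,dx\le\big(L_0(s_0,p)+C\eps\big)|Q| .
\end{equation}

Choose $R_1>R+1$ such that $\Theta(r)\ge\Psi(R+1)(1+R+r)$ for $r\ge R_1$. An affine function which is below $L(s_0,\cdot)$ on $B(0,R_1)$ and nonnegative at $p$ has slope at most $\Psi(R+1)$, and so it is below $L(s_0,\cdot)$ everywhere. Hence restricting $L(s_0,\cdot)$ to $B(0,R_1)$ does not change its convex envelope at $p$. We can therefore write $p$ as a finite convex combination $\sum\lambda_ip_i$ with $|p_i|<R_1$ and $\sum\lambda_iL(s_0,p_i)\le L_0(s_0,p)+\eps$.

Put $c_i=L(s_0,p_i)+\eps$. Among the functions $P_j$ choose $\pi_i$ with $|\pi_i(s_0)-p_i|<\eps^2/2$ and $L(s_0,\pi_i(s_0))<c_i$. Intersecting a suitable $S_n$ with a small closed interval, we obtain a compact set $S$, having $s_0$ as a density point, on which the $\pi_i$ are continuous and these inequalities persist. If some $p_i$ is zero, we replace it by two opposite vectors of length $\eps^2/2$, each with half the weight and with the same $\pi_i$ and $c_i$. Now all $p_i$ are nonzero, and
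\[
|\pi_i(s)-p_i|\le\eps^2,\quad L(s,\pi_i(s))\le c_i\ \text{ for }s\in S,\qquad\sum\lambda_ic_i\le L_0(s_0,p)+2\eps .
\]

The standard lamination (\cite[Lemma 3.11]{Dac}, applied repeatedly) gives a Lipschitz function $v_1$ on the unit square centered at $0$, equal to $p\cdot x$ on the boundary, with $|Dv_1|\le R_1+1$, and disjoint open sets $A_i$ such that $Dv_1=p_i$ on $A_i$ and $\sum_i\big||A_i|-\lambda_i\big|\le\eps$. On the square $Q$ of side $r$ consider $v_r(x)=s_0+rv_1((x-x_0)/r)$. Since $p_i\ne0$, the image under $v_1$ of Lebesgue measure on $A_i$ is absolutely continuous. Hence the proportion of $x_0+rA_i$ on which $v_r\notin S'$ tends to zero with $r$. For small $r$ we apply Lemma~\ref{lusin} on each set $x_0+rA_i$, with $P=\pi_i$ and $\delta=\eps^2$. The resulting function $v$ satisfies $|Dv|\le C$, and $L(v,Dv)\le c_i$ on $x_0+rA_i$ outside a set of total measure $C\eps|Q|$. By (\ref{H2}) this proves (\ref{cell}).

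Almost every $x_0\in E$ is a point of differentiability of $w$ and a Lebesgue point of $1_EL_0(w,Dw)$, with $w(x_0)\notin N$. Let $\ell$ be the tangent affine function at such a point. Let $\zeta$ be a cut-off function equal to $1$ near $\partial Q$ and to $0$ on the concentric square of side $(1-\eps)r$, with $|D\zeta|\le C/(\eps r)$. For small $r$ the function $v+\zeta(w-\ell)$ agrees with $w$ on $\partial Q$, has gradient bounded by $C$, and has energy in $Q$ at most $\int_{Q\cap E}L_0(w,Dw)\,dx+C\eps|Q|$. By Vitali's theorem, finitely many disjoint squares of this kind, contained in $A$ and of side less than $\eps$, cover $E$ up to measure $\eps$. We modify $w$ in each of them, and then let $\eps\to0$.
\end{pf}

\begin{Lemma}\label{bounded}
If $u$ minimizes in $A$ and $(u-m)_+\in W^{1,1}_0(A)$ for some $m\in\R$, then $u$ is essentially bounded from above in $A$.
\end{Lemma}

\begin{pf}
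Add to $N$ the countably many $t$ with $|\{u=t\}|>0$, and call the new set $N'$. Put $W(t)=L(t,0)$ for $t\in N'$ and $W(t)=L_0(t,0)$ otherwise. Let $A_t=\{u>t\}$ and $I(t)=\int_{A_t}L(u,Du)\,dx$. Then
\begin{equation}\label{tail1}
I(t)\le W(t)|A_t|\quad\text{for }t>m .
\end{equation}
For $t\in N'$ this follows by comparison with $\min\{u,t\}$. For $t\notin N'$ we compare with $\min\{u,w_j\}$, where $w_j$ is given by Lemma~\ref{relax} for $w\equiv t$ and $E=A_t$. Here we use that $\{u>w_j\}\to A_t$ in measure and that $L(w_j,Dw_j)$ is uniformly bounded.

Let $m<t\le t'$, and let $\sigma(s)\in\partial L_0(s,0)$ be a bounded measurable selection on $[t,t']$. On $A_t\setminus A_{t'}$ we have $L(u,Du)\ge W(u)+\sigma(u)\cdot Du$ a.e. Extended by zero, the last term is the divergence of a field in $W^{1,1}_0(A;\R^2)$, so its integral vanishes. With $\omega=\inf_{(m,t']}W$ and (\ref{tail1}) we get
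\[
I(t')\le W(t)|A_t|-\omega\big(|A_t|-|A_{t'}|\big).
\]
Letting $W(t)\to\omega$ gives $I(t')\le\omega|A_{t'}|$, and $\omega\le L(m+1,0)$ if $t'\ge m+1$.

By (\ref{H1}) it follows that $\int_{A_t}|Du|\,dx\le C|A_t|$ for all $t\ge m+1$. By the H\"older and Sobolev inequalities, $\eta(t)=\int_A(u-t)_+\,dx$ satisfies $\eta(t)\le C|A_t|^{3/2}=C(-\eta'(t))^{3/2}$ for a.e.\ $t\ge m+1$. So $\eta^{1/3}$ decreases at least linearly as long as it is positive, and $\eta$ vanishes for large $t$.
\end{pf}

We now introduce the comparison functions. Let $|s|\le1$ and $\sigma\in\partial L_0(s,p)$. The corresponding \emph{energy} is $H=\sigma\cdot p-L_0(s,p)$, so that $L_0(s,q)\ge\sigma\cdot q-H$ for all $q$. Taking $q=0$, $|q|=1$, and $|q-p|=1$, we find
\begin{equation}\label{E1}
|\sigma|\le\Psi(|p|+1),\qquad|\sigma|-\Psi(1)\le H\le|p|\,\Psi(|p|+1).
\end{equation}
For $h>0$ choose $M(h)\ge1$ such that $\Theta(r)>(h+\Psi(1))r+\Psi(1)$ for $r>M(h)$. Since $\Theta(|p|)\le\sigma\cdot p-H$, we deduce from (\ref{E1}) that
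\begin{equation}\label{E2}
H\le h\quad\Longrightarrow\quad|p|\le M(h).
\end{equation}

Fix a unit vector $e$, and use orthonormal coordinates $y=(y_1,y_2)$ with $y_2=x\cdot e$. A \emph{profile} in the direction $e$ is a Lipschitz function $k(y_1,s)$ on $\R\times[-1,1]$ such that $\partial_sk$ is bounded below by a positive constant. It \emph{generates} the Lipschitz function $w\colon\R^2\to[-1,1]$ defined by
\[
w(y_1,k(y_1,s))=s,\qquad w=-1\ \text{ if }y_2\le k(y_1,-1),\qquad w=1\ \text{ if }y_2\ge k(y_1,1).
\]
At the point $(y_1,k(y_1,s))$ the gradient of $w$ is $q=(-\partial_1k,1)/\partial_sk$. We call $k$ \emph{calibrated with constant} $\gamma\ge0$ if there are bounded Borel functions $\sigma=(\sigma_1,\sigma_2)$ and $H$ on $\R\times(-1,1)$ such that
\begin{gather}
\sigma\in\partial L_0(s,q),\qquad H=\sigma\cdot q-L_0(s,q)\ge0\quad\text{a.e.},\label{cal1}\\
\partial_1\sigma_1+\partial_sH=-\gamma\quad\text{in the sense of distributions}.\label{cal2}
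\end{gather}
For smooth data, (\ref{cal2}) says that $\dv\partial_pL_0-\partial_sL_0=-\gamma$ along $w$. If $k$ is calibrated, so is $k+t$ for every $t\in\R$. We call a calibrated profile \emph{planar of energy} $h>0$ if $k=\xi(s)$ and $\sigma$ do not depend on $y_1$ and $H\equiv h$. In this case $\gamma=0$, and $w$ is $M(h)$-Lipschitz by (\ref{E2}).

\begin{Lemma}\label{comp}
Let $u$ minimize in $A$, with $|u|\le1/2$, and let $w$ be generated by a calibrated profile. Let $D\subset A$ be a measurable set such that $-1/2\le w<u$ on $D$ and $f:=(u-w)1_D\in W^{1,1}_0(A)$. If $\gamma>0$, then $|D|=0$. If the profile is planar of energy $h$, then $|Df|\le2M(h)$ a.e.
\end{Lemma}

\begin{pf}
We first show that
\begin{equation}\label{minw}
\int_DL(u,Du)\,dy\le\int_DL_0(w,Dw)\,dy .
\end{equation}
Let $w^\tau(y)=w(y_1,y_2+\tau)$. For small $\tau>0$ we have on $D$ that $w+c\tau\le w^\tau\le w+C\tau<1$, with positive constants $c,C$. Also $Dw^\tau\ne0$, and hence $w^\tau\notin N$, a.e.\ on $D$. Lemma~\ref{relax} gives a Lipschitz function $\tilde w$ with $w\le\tilde w\le w+2C\tau$ on $D$ and $\int_DL(\tilde w,D\tilde w)\le\int_DL_0(w^\tau,Dw^\tau)+\tau$. The function $(u-\tilde w)_+1_D=(f-(\tilde w-w)_+)_+$ belongs to $W^{1,1}_0(A)$. Subtracting it from $u$, and using minimality and $L\ge0$, we get
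\[
\int_{D\cap\{u>w+2C\tau\}}L(u,Du)\,dy\le\int_DL_0(w^\tau,Dw^\tau)\,dy+\tau .
\]
As $\tau\to0$ this gives (\ref{minw}), by continuity of translations in $L^1$.

Let $\sigma^\eps$, $H^\eps$ be mollifications of $\sigma$, $H$ in the variable $y_1$ alone, and let $\Phi(y_1,s)=\int_0^s\sigma^\eps(y_1,s')\,ds'$. By (\ref{cal2}), $H^\eps$ has a continuous representative of the form
\[
H^\eps(y_1,s)=g(y_1)-\gamma s-\partial_1\Phi_1(y_1,s).
\]
It is nonnegative, and for a.e.\ $s$ we have $L_0(s,q)\ge\sigma^\eps(y_1,s)\cdot q-H^\eps(y_1,s)$ for all $y_1$ and $q$. For $v\in W^{1,1}(A)$ with $|v|\le1/2$ put
\[
\ell_\eps(v):=\sigma^\eps(y_1,v)\cdot Dv-H^\eps(y_1,v)=\dv\big[\Phi(y_1,v)\big]+\gamma v-g(y_1).
\]
The equality is the chain rule, which is justified by mollifying $\Phi$ in $s$. The excess $\mathcal E_\eps=L(u,Du)-\ell_\eps(u)$ is nonnegative a.e. Indeed, where $Du\ne0$ the null set of exceptional levels can be ignored, and where $Du=0$ we use $L\ge0$ and $H^\eps\ge0$.

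Take $v=u-f$, which equals $w$ on $D$ and $u$ elsewhere. Since $\Phi(y_1,u)-\Phi(y_1,v)\in W^{1,1}_0(A;\R^2)$, we obtain
\[
\int_DL(u,Du)\,dy=\int_D\mathcal E_\eps\,dy+\gamma\int_Df\,dy+\int_D\ell_\eps(w)\,dy .
\]
The map $(y_1,s)\mapsto(y_1,k(y_1,s))$ is bi-Lipschitz, so by (\ref{cal1}) the last integral tends to $\int_DL_0(w,Dw)\,dy$ as $\eps\to0$. Together with (\ref{minw}) this yields
\[
\limsup_{\eps\to0}\int_D\mathcal E_\eps\,dy+\gamma\int_Df\,dy\le0 .
\]
If $\gamma>0$, then $|D|=0$. In the planar case mollification has no effect, so $L(u,Du)=\sigma(u)\cdot Du-h$ a.e.\ on $D$. By (\ref{H1}) and (\ref{E1}), $\Theta(|Du|)\le(h+\Psi(1))|Du|$ there. Hence $|Du|\le M(h)$ a.e.\ on $D$, and $|Df|\le2M(h)$.
\end{pf}

Planar profiles of given energy need not be unique, but they form a connected family as the direction turns.

\begin{Lemma}\label{planar}
Let $c>0$, $h=1+c^{-1}\Psi(c^{-1}+1)$, and $s_0\in[-1,1]$. There is a $2\pi$-periodic family of nonempty convex sets $\Xi(\theta)\subset C([-1,1])$, $\theta\in\R$, with closed graph, such that every $\xi\in\Xi(\theta)$ is a planar profile of energy $h$ in the direction $e=(\cos\theta,\sin\theta)$ and satisfies $\xi(s_0)=0$ and $1/M(h)\le\xi'\le c$.
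\end{Lemma}

\begin{pf}
The function $b\mapsto b(L_0(s,e/b)+h)$ is convex on $(0,\infty)$, is continuous in $(\theta,b)$, and tends to $+\infty$ at both ends, uniformly in $\theta$. Its minimizers form an interval $[b^-(s,\theta),b^+(s,\theta)]$. The functions $b^\pm$ are measurable in $s$; in $\theta$, $b^+$ is upper semicontinuous and $b^-$ is lower semicontinuous.

Let $b$ be a minimizer and $\mu$ the minimum value. Then $L_0(s,te)\ge\mu t-h$ for $t>0$, with equality at $t=1/b$. Hence $\mu=\sigma\cdot e$ for some $\sigma\in\partial L_0(s,e/b)$, and the corresponding energy is $h$. By (\ref{E1}) and (\ref{E2}), $1/M(h)\le b\le c$.

Let $\Xi(\theta)$ consist of the Lipschitz functions $\xi$ with $\xi(s_0)=0$ and $b^-(\cdot,\theta)\le\xi'\le b^+(\cdot,\theta)$ a.e. A measurable selection of $\sigma$ shows that they are planar profiles of energy $h$. The graph is closed by Fatou's lemma, applied to the integrals of $b^\pm$ over subintervals.
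\end{pf}

The next lemma is the core of the proof. It provides a strict supersolution whose level lines all follow a prescribed curve, with a gradient bound depending only on $\Theta$ and $\Psi$.

\begin{Lemma}\label{barrier}
There is $c=c(\Theta,\Psi)\in(0,1/8]$ such that in every direction there is a profile $k$, calibrated with constant $\gamma=1$, which satisfies
\[
\partial_sk\ge c,\qquad|k(y_1,s)-\cos\pi y_1|\le1/4 .
\]
\end{Lemma}

\begin{pf}
\emph{Step 1: a convex integrand.} For $|s|\le1$ and $\zeta=(a,b)$ with $b>0$, put $q=(-a,1)/b$ and
\[
G(s,\zeta):=b\,\big(L_0(s,q)+2-s\big).
\]
This function is nonnegative and convex in $\zeta$. Let $z=(z_1,z_2)$ be a subgradient at $\zeta$. Dividing the subgradient inequality at $(a',b')$ by $b'$, we see that
\begin{equation}\label{dict}
\sigma:=\big(-z_1,\;G(s,\zeta)-z\cdot\zeta\big)\in\partial L_0(s,q),\qquad\sigma\cdot q-L_0(s,q)=2-s-z_2 .
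\end{equation}

Let $\beta(r)=\sqrt{1+r_+^2}-1$, a convex $C^1$ function with $0\le\beta'\le1$. Put $C_0=\Psi(40)+2$ and fix $\kappa>60C_0/\beta(1/16)$. For $|a|\le4$ we have $1/b\le|q|\le5/b$. By (\ref{E1}), (\ref{E2}), and (\ref{dict}) there are $b_0\le1/16$ and $b_1\ge1$, depending only on $\Theta$ and $\Psi$, such that for $|a|\le4$
\[
z_2\le-\kappa-1\ \text{ if }b\le2b_0,\qquad z_2\ge1/2\ \text{ if }b\ge b_1/2 .
\]
On the rectangle $\mathcal K=[-4,4]\times[b_0/2,2b_1]$ the subgradients of $G(s,\cdot)$ are bounded by a constant $\lambda$ independent of $s$. Let
\[
\tilde G(s,\zeta):=\inf_{b'>0,\ a'\in\R}\big\{G(s,a',b')+\lambda|\zeta-(a',b')|\big\},\qquad\zeta\in\R^2 .
\]
It is nonnegative, convex and $\lambda$-Lipschitz in $\zeta$, and equal to $G$ on $\mathcal K$. Let $G_j$ be the mollification of $\tilde G$ in $\zeta$ at scale $1/j$, plus $|\zeta|^2/j$. For large $j$ and $|a|\le\pi$ we have $\partial_bG_j<-\kappa$ at $b=b_0$ and $\partial_bG_j>0$ at $b=b_1$. By convexity,
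\begin{equation}\label{range}
|a|\le\pi,\quad-\kappa\le\partial_bG_j(s,a,b)\le0\quad\Longrightarrow\quad b_0\le b\le b_1 .
\end{equation}

\emph{Step 2: a problem with bounded boundary flux.} Let $\mathbb T=\R/2\mathbb Z$, $\Sigma=\mathbb T\times(-1,1)$, and $k_0(y_1)=\cos\pi y_1$. For $k\in H^1(\Sigma)$ let $k^\pm$ be the traces at $s=\pm1$, and set
\[
J(k):=\int_\Sigma G_j(s,Dk)+\kappa\int_{\mathbb T}\Big[\beta\big(k^+-k_0-\tfrac18\big)+\beta\big(k_0-\tfrac18-k^-\big)\Big],
\]
where $Dk=(\partial_1k,\partial_sk)$. This functional is convex, continuous, and coercive, since the boundary terms control the mean value of $k$. Let $k$ be a minimizer, and put
\[
z=D_\zeta G_j(s,Dk),\qquad g^+=\kappa\beta'\big(k^+-k_0-\tfrac18\big),\qquad g^-=\kappa\beta'\big(k_0-\tfrac18-k^-\big).
\]
Then $z\in L^2(\Sigma;\R^2)$, $0\le g^\pm\le\kappa$, and
\begin{equation}\label{EL}
\int_\Sigma z\cdot D\phi+\int_{\mathbb T}(g^+\phi^+-g^-\phi^-)=0\qquad\text{for all }\phi\in H^1(\Sigma).
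\end{equation}
A subscript $t$ will denote translation in $y_1$, as in $k_t(y_1,s)=k(y_1+t,s)$.

We claim that $|\partial_1k|\le\pi$. Subtract (\ref{EL}) from its translate and take $\phi=(k_t-k-\pi|t|)_+$. Since $k_0$ is $\pi$-Lipschitz and $\beta'$ is nondecreasing, $g^+_t\ge g^+$ where $\phi^+>0$, and $g^-_t\le g^-$ where $\phi^->0$. So the boundary terms are nonnegative, and the strict convexity of $G_j$ gives $D\phi=0$. As $k_t-k$ has mean zero, $\phi=0$. This proves the claim.

Next we claim that $-\kappa\le z_2\le0$. Since $\dv z=0$, there is a function $\psi$ on $\R\times(-1,1)$ with $\partial_s\psi=z_1$ and $\partial_1\psi=-z_2$. By (\ref{EL}) its traces at $s=\pm1$ have derivatives $g^\pm$. For $t>0$ the function $\psi_t-\psi$ is periodic, and its traces lie in $[0,\kappa t]$. Hence $\chi=(\psi_t-\psi-\kappa t)_+$ belongs to $H^1_0(\Sigma)$, and
\[
0=\int_\Sigma(\partial_s\chi,-\partial_1\chi)\cdot D(k_t-k)=\int_{\{\chi>0\}}(z_t-z)\cdot(Dk_t-Dk).
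\]
By strict convexity $Dk_t=Dk$, and so $z_t=z$, a.e.\ on $\{\chi>0\}$. Thus $D\chi=0$ and $\chi=0$. The same argument applies to $(\psi-\psi_t)_+$. Therefore $0\le\partial_1\psi\le\kappa$, as claimed. By (\ref{range}),
\begin{equation}\label{kb}
|\partial_1k|\le\pi,\qquad b_0\le\partial_sk\le b_1 .
\end{equation}

The boundary terms of $J$ vanish at $k_0+s/8$, and $G(s,a,1/8)\le(\Psi(40)+3)/8$ for $|a|\le4$. Hence $J(k)\le J(k_0+s/8)\le C_0$ for large $j$. Suppose that $k^+-k_0>1/4$ somewhere. This function is $2\pi$-Lipschitz, so $k^+-k_0-1/8\ge1/16$ on an interval of length $1/60$, and $J(k)>C_0$ by the choice of $\kappa$. Thus $k^+\le k_0+1/4$, and in the same way $k^-\ge k_0-1/4$. Since $k$ increases with $s$, we have $|k-k_0|\le1/4$ on $\Sigma$.

\emph{Step 3: passage to the limit.} Call $k^j$, $z^j$ the functions just obtained. They are bounded in $W^{1,\infty}$ and $L^\infty$ respectively. Along a subsequence, $k^j\to k$ uniformly and $z^j\to z$ weakly$^*$. The limits satisfy (\ref{kb}), $|k-k_0|\le1/4$, $\dv z=0$, and $z_2\le0$. For nonnegative $\phi\in C_c^\infty(\Sigma)$ we have
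\[
\int\phi\,z^j\cdot Dk^j=-\int k^jz^j\cdot D\phi\ \longrightarrow\ \int\phi\,z\cdot Dk .
\]
Fix $\zeta\in\R^2$, multiply the inequality $G_j(s,\zeta)\ge G_j(s,Dk^j)+z^j\cdot(\zeta-Dk^j)$ by $\phi$, and integrate. The functions $G_j$ converge to $\tilde G$ uniformly for bounded $\zeta$, and $\int\phi\,\tilde G(s,Dk)$ is lower semicontinuous in $k$. So we can pass to the limit, and $z$ is a.e.\ a subgradient of $\tilde G(s,\cdot)$ at $Dk$. Since $Dk$ lies in the interior of $\mathcal K$, it is also a subgradient of $G(s,\cdot)$.

Define $\sigma$ by (\ref{dict}), and $H=2-s-z_2\ge1$. Then (\ref{cal1}) holds, and $\partial_1\sigma_1+\partial_sH=-\dv z-1=-1$. The lemma follows with $c=b_0$.
\end{pf}

From now on $c$ is the constant of Lemma~\ref{barrier}, $h$ is the corresponding energy in Lemma~\ref{planar}, and $M=M(h)$. They depend only on $\Theta$ and $\Psi$.

In the next two lemmas $u$ minimizes in $B=B(0,5)$ and $|u|\le1/2$. We fix a representative of $u$, with $|u|\le1/2$ everywhere, which is absolutely continuous on almost all chords of $B$ parallel to the $x_1$ and $x_2$ axes \cite[Theorem 2.1.4]{Zie}. We call these chords \emph{good} and denote their union by $X$. They do not depend on the direction $e$. A \emph{path} is a polygonal line made of finitely many closed segments of good chords. Thus $u$ is continuous along every path. Any two points of $X$ in a connected open subset of $B$ are joined by a path in that subset.

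Given a Lipschitz function $w$, a \emph{piece} of $\{u>w\}$ is a set $D\subset X\cap\{u>w\}$ which contains every path in $\{u>w\}$ that meets it.

\begin{Lemma}\label{piece}
Let $w$ be generated by a calibrated profile, and let $D$ be a piece of $\{u>w\}$ with $\overline D\subset B$. If $\gamma>0$, then $D$ is empty. If the profile is planar of energy $h$, then $f=(u-w)1_D$ is $2M$-Lipschitz on every good chord.
\end{Lemma}

\begin{pf}
On a good chord, $D$ is a union of components of the relatively open set $\{u>w\}$. So $f$ is absolutely continuous on this chord, with derivative $1_D(u-w)'$. Being continuous on almost all chords in both directions, $f$ is measurable, and so is $D=\{f>0\}$. The characterization of Sobolev functions by absolute continuity on lines gives $f\in W^{1,1}_0(B)$.

Every component of $B\cap\{w<-1/2\}$ reaches $\partial B$, because $w$ is nondecreasing in $y_2$. If $D$ met such a component, it would contain all its points in $X$, contrary to $\overline D\subset B$. Hence $w\ge-1/2$ on $D$, and Lemma~\ref{comp} applies.

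Thus $f$ agrees a.e.\ with a function $\tilde f$ which is zero in the first case and $2M$-Lipschitz in the second. By continuity $f=\tilde f$ on almost every good chord in each direction. These chords cross any given good chord in a dense set, so $f=\tilde f$ on $X$.
\end{pf}

We can now exclude long and thin pieces.

\begin{Lemma}\label{finger}
Let $U$ be generated by a planar profile $\xi$ in the direction $e$, with $\xi'\le c$ and $|\xi|<1/4$. Let $\bar x\in X\cap B(0,1)$ with $u(\bar x)>U(\bar x)$. Suppose that the smallest piece of $\{u>U\}$ containing $\bar x$ is not contained in $B(0,4)$. Then there is a path in $\{u>U\}$ from $\bar x$ to the half-plane $\{x\cdot e<-1/4\}$.
\end{Lemma}

\begin{pf}
We work in the coordinates $y$. Note that $U=-1$ for $y_2\le-1/4$ and $U=1$ for $y_2\ge1/4$. Suppose that the conclusion fails. Then a path in $\{u>U\}$ from $\bar x$ to the complement of $B(0,4)$ stays in the strip $|y_2|\le1/4$. It contains a path $\Gamma$ which crosses the rectangle
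\[
\mathcal R=(1,3)\times(-2,2),
\]
or its mirror image in $\{y_1=0\}$, from one vertical side to the other. The two cases are treated in the same way, and we consider the first. Let $D^0$ be the set of points which can be joined to $\{y_2<-1/4\}$ by a path in $\mathcal R\cap\{u>U\}$. It contains $X\cap\mathcal R\cap\{y_2<-1/4\}$, and by assumption it does not meet $\Gamma$.

Let $k$ be the profile of Lemma~\ref{barrier}, and let $w_t$ be generated by $k+t$. Since $k(y_1,s)-\xi(s)$ is nondecreasing in $s$,
\begin{equation}\label{up}
w_t(y)<U(y),\quad y_2'\ge y_2\quad\Longrightarrow\quad w_t(y_1,y_2')\le U(y_1,y_2').
\end{equation}
Indeed, otherwise we could choose $s\in(w_t(y),U(y))$ and $s'\in(U(y_1,y_2'),w_t(y_1,y_2'))$. Then $s<s'$, while $\xi(s)<y_2<k(y_1,s)+t$ and $k(y_1,s')+t<y_2'<\xi(s')$, which is impossible.

We have $w_{-2}=1$ for $y_2\ge-3/4$, so $w_{-2}\ge U$ everywhere. Let $t^*$ be the largest $t\in[-2,0]$ such that $w_t\ge U$ on $D^0$, and put
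\[
D^1:=\big(X\cap\mathcal R\cap\{u>w_{t^*}\}\big)\setminus D^0 .
\]
At a point of $D^1$ we have $-1/4\le y_2<k(y_1,1)+t^*\le\cos\pi y_1+1/4$. Hence
\[
D^1\subset[4/3,8/3]\times[-1/4,5/4]\Subset\mathcal R .
\]
Along a path in $\mathcal R\cap\{u>w_{t^*}\}$, membership in $D^0$ is an open condition. It is also a closed condition, since at a limit point we have $u>w_{t^*}\ge U$. So a path in $\{u>w_{t^*}\}$ which starts in $D^1$ can neither enter $D^0$ nor leave $\mathcal R$. This shows that $D^1$ is a piece of $\{u>w_{t^*}\}$, and by Lemma~\ref{piece} it is empty. In particular $w_{t^*}\ge u$ on $\Gamma$. By compactness there is $\delta>0$ such that
\begin{equation}\label{gap}
w_{t^*}\ge U+\delta\quad\text{on }\Gamma .
\end{equation}

The path $\Gamma$ meets the segment $\{y_1=2,\ |y_2|\le1/4\}$, on which $w_0=-1$. Therefore $t^*<0$. Take $t$ slightly larger than $t^*$. By (\ref{gap}) we still have $w_t>U$ on $\Gamma$, while by the definition of $t^*$ there is $\bar y\in D^0$ with $w_t(\bar y)<U(\bar y)$.

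Join the bottom of $\mathcal R$ to $\bar y$ by a vertical segment in $\{y_2<-1/4\}$ followed by a path in $D^0$. Then continue vertically from $\bar y$ to the top of $\mathcal R$. This curve must meet $\Gamma$, and can do so only on its last segment. There $w_t\le U$ by (\ref{up}), a contradiction.
\end{pf}

\begin{pf}[Proof of Theorem \ref{T2}]
Let $m$ lie between the essential infimum and supremum of $u$. The function $(u(x_0+rx/12)-m)/(2\Lambda r)$ is bounded by $1/2$, and minimizes in $B(0,12)$ for the Lagrangian $L(m+2\Lambda rs,24\Lambda p)$. This Lagrangian satisfies (\ref{H1}) and (\ref{H2}) with functions depending only on $\Theta,\Psi,\Lambda$. So we may assume that $u$ minimizes in $B(0,12)$ and $|u|\le1/2$. We fix a representative as above. It is enough to prove that
\[
|u(x^+)-u(x^-)|\le5M|x^+-x^-|
\]
whenever $x^+,x^-\in B(0,6)$ lie on the same good chord and $d:=|x^+-x^-|\le1$. Suppose instead that $u(x^+)-u(x^-)>5Md$. We move the origin to the midpoint of $x^+$ and $x^-$, and restrict $u$ to $B=B(0,5)$.

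Let $\Xi(\theta)$ be given by Lemma~\ref{planar} for $s_0=(u(x^+)+u(x^-))/2$. Fix $\theta\in\R$ and $\xi\in\Xi(\theta)$, put $e=(\cos\theta,\sin\theta)$, and let $U$ be generated by $\xi$. Then $|\xi|\le3c/2<1/4$. Since $U(0)=s_0$ and $U$ is $M$-Lipschitz,
\[
u(x^+)-U(x^+)>2Md,\qquad u(x^-)-U(x^-)<-2Md .
\]
The smallest piece of $\{u>U\}$ containing $x^+$ does not contain $x^-$. By Lemma~\ref{piece} it cannot lie in $B(0,4)$. By Lemma~\ref{finger} there is a path in $\{u>U\}$ from $x^+$ to $\Pi^+:=\{x\cdot e<-1/4\}$.

The function $-u$ minimizes for the Lagrangian $L(-s,-p)$, which satisfies the same bounds. For this Lagrangian, $-U$ is generated by the planar profile $-\xi(-s)$, of energy $h$, in the direction $-e$. Hence there is also a path in $\{u<U\}$ from $x^-$ to $\Pi^-:=\{x\cdot e>1/4\}$.

The two sets
\[
V^\pm:=\{x\in X\mid\pm(u(x)-U(x))>0\}\cup\Pi^\pm
\]
are disjoint. Let $\Gamma^\pm\colon[0,1]\to V^\pm$ be any continuous curves from $x^\pm$ to $\Pi^\pm$. The vector $\Gamma^-(t')-\Gamma^+(t)$ never vanishes, so it has a continuous argument $\omega(t,t')$ on $[0,1]^2$. At $(1,1)$ its scalar product with $e$ is positive, and we normalize $\omega$ by $|\omega(1,1)-\theta|<\pi/2$. We define
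\[
\alpha(\theta,\xi):=\omega(0,0).
\]
This is one of the arguments of the fixed vector $x^--x^+$.

Let us check that $\alpha$ does not depend on the curves. Prolonging $\Gamma^+$ inside $\Pi^+$ does not affect it, so two choices of $\Gamma^+$ may be assumed to have the same endpoint. With $\Gamma^-$ fixed, $\omega(1,0)$ is then the same for both. The two values of $\omega(0,0)$ differ by $2\pi$ times the winding number about $x^-$ of a closed curve in $V^+$. This number is zero, because $x^-$ is joined to infinity within $V^-$. The same argument applies to $\Gamma^-$.

Take for $\Gamma^\pm$ the paths found above. Along them $u$ is continuous, and $U$ depends continuously on $(\theta,\xi)$, uniformly on $B$. So the same paths can be used for all nearby parameters, and $\alpha$ is locally constant on the graph of $\Xi$. As $\Xi(\theta)$ is convex, $\alpha$ depends only on $\theta$. As the graph is closed and the profiles are equi-Lipschitz, Ascoli's theorem shows that $\alpha$ is locally constant in $\theta$. Hence it is constant on $\R$.

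On the other hand, replacing $\theta$ by $\theta+2\pi$ changes nothing but the normalization of $\omega$, so $\alpha(\theta+2\pi)=\alpha(\theta)+2\pi$. This contradiction proves the theorem.
\end{pf}

\begin{pf}[Proof of Theorem \ref{T1}]
Let $x_0\in\Omega$. For almost every small square $Q$ centered at $x_0$, the trace of $u$ on $\partial Q$ is absolutely continuous, and therefore bounded. Lemma~\ref{bounded}, applied to $u$ and to $-u$, shows that $u$ is bounded in $Q$. The conclusion follows from Theorem~\ref{T2}.
\end{pf}

\begin{pf}[Proof of Corollary \ref{C}]
By Lemma~\ref{bounded}, $u$ is bounded, and after rescaling we may assume that $|u|\le1/2$. Take a point of $\partial\Omega$ as the origin, and choose $e$ with $x\cdot e\ge0$ on $\Omega$. Let $U$ be generated by a profile of Lemma~\ref{planar} in this direction, with $s_0=0$. Then $U\ge0$ on $\Omega$, so $f=(u-U)_+\in W^{1,1}_0(\Omega)$. By Lemma~\ref{comp} the extension of $f$ by zero is $2M$-Lipschitz. Hence $u\le U+f\le3M|x|$.

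The same applies to $-u$ and to every boundary point, so $|u|\le3M\operatorname{dist}(\cdot,\partial\Omega)$. For $x\in\Omega$ we now apply Theorem~\ref{T2} in $B(x,r)$, with $r=\min\{1,\operatorname{dist}(x,\partial\Omega)\}$ and $\Lambda=12M$.
\end{pf}

\section{DuBois-Reymond Necessary Conditions}\label{DuB}

For double integrals the DuBois-Reymond condition states that the energy-momentum tensor is divergence free. For curves in $\R^m$ it is obtained in \cite[Section 3]{DF} under additional assumptions on $L$. In the scalar case Lemma~\ref{relax} makes such assumptions unnecessary.

\begin{Theorem}\label{T3}
Let $u$ be a local minimizer in $\Omega$, and let $E=\{Du\ne0\}$. There is $\sigma\in L^\infty_{\rm loc}(\Omega;\R^2)$ such that, for a.e.\ $x\in E$,
\begin{equation}\label{W}
L(u,q)\ge L(u,Du)+\sigma\cdot(q-Du)\qquad\text{for all }q\in\R^2,
\end{equation}
and, in the sense of distributions in $\Omega$,
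\begin{equation}\label{DR}
\dv(\sigma\,\partial_iu)=\partial_i\big[L(u,Du)\big],\qquad i=1,2 .
\end{equation}
\end{Theorem}

\begin{pf}
Put $\hat L(s,p)=L_0(s,p)$ for $p\ne0$ and $\hat L(s,0)=L(s,0)$. Fix an open set $A\Subset\Omega$. By Theorem~\ref{T1}, $u$ is Lipschitz on $A$. We claim that
\begin{equation}\label{rel}
\int_AL(u,Du)\,dx\le\int_A\hat L(w,Dw)\,dx\qquad\text{for all }w\in u+W^{1,\infty}_0(A).
\end{equation}
Indeed, $w\notin N$ a.e.\ on $E_w=A\cap\{Dw\ne0\}$. We apply Lemma~\ref{relax} to $E_w$ in an open set $A'$ with $E_w\subset A'\subset A$, and leave $w$ unchanged outside $A'$. By minimality, (\ref{rel}) holds up to an error $C|A'\setminus E_w|$, where $C$ does not depend on $A'$. This error can be made arbitrarily small.

Taking $w=u$ in (\ref{rel}) gives $L(u,Du)=L_0(u,Du)$ a.e.\ on $E$. Next let $\phi\in C_c^\infty(A;\R^2)$ and take $w=u\circ({\rm id}+t\phi)^{-1}$ with small $t>0$. After a change of variables, the right-hand side of (\ref{rel}) is
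\[
\int_A\hat L\big(u,Du\,(I+tD\phi)^{-1}\big)\det(I+tD\phi)\,dx ,
\]
where $Du$ is a row vector. Let $L_0'(s,p;\eta)$ be the directional derivative of $L_0(s,\cdot)$ at $p$. Differentiating at $t=0$ by dominated convergence, we obtain
\[
-\int_AL(u,Du)\dv\phi\,dx\le\mathcal N(-Du\,D\phi),\qquad\mathcal N(\eta):=\int_{A\cap E}L_0'(u,Du;\eta)\,dx .
\]
The functional $\mathcal N$ is sublinear and continuous on $L^1(A\cap E;\R^2)$. The inequality, applied to $\pm\phi$, shows that its left-hand side is a well-defined linear functional of $-Du\,D\phi$. By the Hahn--Banach theorem it extends to a linear functional below $\mathcal N$. This extension is represented by a bounded field $\sigma$ with $\sigma\in\partial L_0(u,Du)$ a.e.\ on $A\cap E$. Setting $\sigma=0$ outside $E$, we have
\[
\int_A\sigma\cdot(Du\,D\phi)\,dx=\int_AL(u,Du)\dv\phi\,dx ,
\]
which is (\ref{DR}) in $A$.

We finally exhaust $\Omega$ by such sets and take a weak$^*$ limit. This is possible because the sets $\partial L_0(u,Du)$ are convex, closed, and locally uniformly bounded. Inequality (\ref{W}) follows from $L\ge L_0$ and $L(u,Du)=L_0(u,Du)$.
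\end{pf}

\section{Other Dimensions}\label{dim}

Hypotheses (\ref{H1}) and (\ref{H2}), and the notion of local minimizer, make sense for maps from an open subset of $\R^n$ to $\R^m$.

\begin{Theorem}\label{T4}
Let $n,m\ge1$. The following conditions are equivalent:
\begin{itemize}
\item[(a)] for every Borel function $L\colon\R^m\times\R^{m\times n}\to\R_+$ satisfying (\ref{H1}) and (\ref{H2}), all local minimizers are locally Lipschitz;
\item[(b)] $n=1$ or $(n,m)=(2,1)$.
\end{itemize}
\end{Theorem}

\begin{pf}
For $n=1$, (a) follows from \cite[Theorem 2.1]{DF}. For $(n,m)=(2,1)$ it is Theorem~\ref{T1}. In the remaining cases it suffices to give counterexamples for $(n,m)=(3,1)$ and $(2,2)$. Further variables and components can then be added trivially, by adding the squares of the new partial derivatives to $L$.

For $(n,m)=(3,1)$ we use an example of the type found by Giaquinta \cite{Gia} and Marcellini \cite{Mar}. Write $p=(p',p_3)$ and $\rho=(x_1^2+x_2^2)^{1/2}$, and in $\{x_3>0\}$ consider
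\[
L(p)=\tfrac23|p'|^{3/2}+\tfrac19|p_3|^9,\qquad u=a\,x_3^{6/5}\rho^{-1/5},
\]
where $a>0$ solves $(a/5)^{1/2}=4(6a/5)^8$. The field $\sigma=DL(Du)$ has radial component $-(a/5)^{1/2}x_3^{3/5}\rho^{-3/5}$ and third component $(6a/5)^8x_3^{8/5}\rho^{-8/5}$. So $\dv\sigma=0$ for $\rho>0$. The flux through a cylinder of radius $\rho$ around the axis is locally $O(\rho^{2/5})$, so $\dv\sigma=0$ in distributions. Moreover $L(Du)$, $|\sigma'|^3$, and $|\sigma_3|^{9/8}$ are locally $O(\rho^{-9/5})$, and hence locally integrable. By mollification $\int\sigma\cdot D\phi\,dx=0$ for every compactly supported $\phi$ with $D'\phi\in L^{3/2}$ and $\partial_3\phi\in L^9$. By convexity $u$ is a local minimizer, and it is unbounded near the axis.

For $(n,m)=(2,2)$ we use the radial stretching of quasiconformal theory:
\[
L(P)=\max\big\{|P|^2,\tfrac52\det P\big\},\qquad u(x)=x|x|^{-1/2},
\]
where $|P|$ is the Euclidean norm. Here $|Du|^2=\frac52\det Du=\frac54|x|^{-1}$. Every competitor $v$ of finite energy has $Dv\in L^2$, so
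\[
\int_AL(Dv)\,dx\ge\tfrac52\int_A\det Dv\,dx=\tfrac52\int_A\det Du\,dx=\int_AL(Du)\,dx .
\]
Thus $u$ is a local minimizer, and it is not Lipschitz at the origin.
\end{pf}

\end{document}
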